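\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,dsfont,hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\title[Helicoids with handles in hyperbolic space]{Embedded helicoids with handles in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathds R}
\newcommand{\C}{\mathds C}
\newcommand{\Z}{\mathds Z}
\newcommand{\Hy}{\mathds H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}\newtheorem*{teo_intro}{Theorem}
\theoremstyle{plain}\newtheorem{teo}{Theorem}[section]
\theoremstyle{plain}\newtheorem{prop}[teo]{Proposition}
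\theoremstyle{plain}\newtheorem{lem}[teo]{Lemma}
\theoremstyle{plain}\newtheorem*{propA}{Proposition}
\theoremstyle{definition}\newtheorem{defin}[teo]{Definition}
\theoremstyle{definition}\newtheorem{example}[teo]{Example}
\theoremstyle{remark}\newtheorem{rem}[teo]{Remark}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We prove that hyperbolic $3$-space contains properly embedded minimal surfaces of every even genus that have one end and are asymptotic to a helicoid. For a given even genus, every helicoid of sufficiently small pitch occurs. The surfaces are obtained by joining consecutive sheets of the helicoid with two staircases of catenoidal necks, which are held in equilibrium by the ambient curvature.
\end{abstract}

\maketitle

\section{Introduction}
The helicoid is the model for all nonflat embedded minimal surfaces with finite genus and one end in Euclidean space. By a theorem of Meeks and Rosenberg~\cite{MR}, it is the only nonflat properly embedded minimal disk in $\R^3$, and every one-ended example of finite positive genus is asymptotic to it, see Bernstein and Breiner~\cite{BB}. Proving that such \emph{helicoids with handles} exist turned out to be difficult. An example of genus one was found by Hoffman, Karcher and Wei~\cite{HKW}, and embedded examples of genus one were obtained by Weber, Hoffman and Wolf~\cite{WHW} and by Hoffman and White~\cite{HW}. Periodic examples of higher genus are due to Traizet and Weber~\cite{TW}. Finally, Hoffman, Traizet and White~\cite{HTW} constructed helicoidal surfaces of every genus in $S^2(r)\times\R$, and then in $\R^3$ by letting $r\to+\infty$. In this paper, we study the existence problem in hyperbolic space $\Hy^3$, where, as far as we know, no helicoid with handles of any genus has been found before.

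There is no shortage of embedded minimal surfaces with nontrivial topology in $\Hy^3$, see Anderson~\cite{An} and de Oliveira and Soret~\cite{OS}. In fact, Mart\'in and White~\cite{MW} showed that every open orientable surface occurs. In these constructions, the boundary at infinity is designed so as to force the topology. This freedom is not available in our problem, since the boundary at infinity is prescribed, and it is invariant under a one-parameter group of screw motions.

In order to state the result, write the metric of $\Hy^3$ in cylindrical coordinates around a geodesic $Z$,
\begin{equation*}
\dd\rho^2+\sinh^2\!\rho\,\dd\theta^2+\cosh^2\!\rho\,\dd z^2,
\end{equation*}
where we allow $\rho<0$ by identifying $(-\rho,\theta,z)$ with $(\rho,\theta+\pi,z)$. The \emph{helicoid of pitch $c>0$} is the properly embedded minimal disk
\begin{equation*}
\mathsf H_c=\big\{(\rho,\theta,c\,\theta):\rho,\theta\in\R\big\},
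\end{equation*}
see Mori~\cite{Mo}, do Carmo and Dajczer~\cite{dCD} and, regarding its stability, Wang~\cite{Wa}. Its boundary at infinity is a double logarithmic spiral. We say that a surface is \emph{asymptotic to $\mathsf H_c$} if, outside a compact set, it is parametrized by $\big(\rho,\theta,c\,\theta+f(\rho,\theta)\big)$, where $(\rho,\theta)$ ranges over the complement of a compact subset of $\R^2$, and the displacement $|f|\cosh\rho$ tends to zero as $(\rho,\theta)\to\infty$. Such a surface has the same boundary at infinity as $\mathsf H_c$. Our main result is the following:

\begin{teo_intro}
For every integer $g\ge1$ there exists $c_g>0$ such that, for all $0<c<c_g$, there is a complete, connected, properly embedded minimal surface $\Sigma\subset\Hy^3$ of genus $2g$, with one end, which is asymptotic to $\mathsf H_c$. Moreover, $\Sigma$ contains the axis $Z$ and is invariant under the half-turn around it.
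\end{teo_intro}

Some restriction on the pitch is necessary. The principal curvatures of $\mathsf H_c$ are bounded by $1/c$ in absolute value, and its boundary at infinity is a quasicircle. Thus, if $c\ge1$, this curve bounds no other properly embedded minimal surface, by a theorem of Huang, Lowe and Seppi~\cite{HLS}.

The proof is a gluing construction. If $c$ is small, then $\mathsf H_c$ looks, away from its axis, like a stack of nearly parallel planes, and consecutive ones can be joined by small catenoidal necks. Each neck feels a force due to the spiraling of the sheets, and another one due to the other necks. Forces between necks were used by Traizet~\cite{Tr} to construct minimal surfaces from stacks of planes. For necks between the sheets of a helicoid, they appear in \cite[Part II]{HTW}, where they serve to \emph{exclude} degenerations. In $\Hy^3$ there is a third force, because the distance between consecutive sheets grows like $\cosh\rho$. The three forces have the same size at distance of order $|\log c|^{-1/2}$ from the axis, and this is where we place the necks.

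The minimal surface equation near $\mathsf H_c$ is studied in Section~\ref{sec:multigraphs}, with estimates that are uniform as $c\to0$. In Section~\ref{sec:balanced}, we solve the equations of equilibrium for any number of necks. We do not have explicit solutions, so we show instead that these equations have nonzero degree on a suitable set of \emph{staircases}. Approximate solutions are built in Section~\ref{sec:approximate}. Here, we follow the idea of matching catenoids to singular solutions of the linearized equation, as in Kapouleas~\cite{Ka} and Mazzeo, Pacard and Pollack~\cite{MPP}. They are corrected to minimal surfaces in Section~\ref{sec:exact}. The screw motions of $\mathsf H_c$ make the problem degenerate. As in equivariant implicit function theorems, see Bettiol, Piccione and Siciliano~\cite{BPS}, we work on a slice for this action and recover the missing equation from the invariance of the area functional, used in the form of a flux identity~\cite{KKS}.

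Finally, let us indicate what remains open. The half-turn around $Z$ is used in an essential way in our linear estimates, and it forces the necks to come in pairs. For this reason, we do not obtain surfaces of odd genus. We also do not determine the optimal range of pitches for a given genus.

\section{Helicoidal multigraphs}\label{sec:multigraphs}
Throughout the paper, the integer $g\ge1$ and a H\"older exponent $\alpha\in\left]0,1\right[$ are fixed, $c>0$ is small, and
\begin{equation*}
L=\log\tfrac1c,\qquad R=\tfrac14\log L,\qquad \delta=c^{1/4}.
\end{equation*}
The symbols $O$, $o$, $\lesssim$ and $\asymp$ refer to $c\to0$, and are uniform in all other parameters. We write $O^*(A)$ for a quantity that is $O(L^kA)$ for some fixed $k$. The Euclidean inner product of $\C=\R^2$ is denoted by $\langle\cdot,\cdot\rangle$, and $\Delta$ is the flat Laplacian.

\subsection{The minimal surface equation}
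Set
\begin{equation*}
S=\sinh\rho,\quad V=\cosh\rho,\quad W=\sqrt{S^2+c^2V^2},\quad \mu=\frac{c^2V^2}{W^2},\quad b=\frac{SV}{W}.
\end{equation*}
Define $s=\int_0^\rho\dd\rho/W$. Then $w=s+i\theta$ is a conformal coordinate on $\mathsf H_c$, which ranges over a strip $\Pi=\{|s|<s_\infty\}$. We regard the above quantities as functions of $s$, and denote $s$-derivatives by primes. A direct computation gives
\begin{equation}\label{eq:derivatives}
S'=VW,\quad V'=SW,\quad W'=(1+c^2)SV,\quad b'=S^2+\mu,\quad b''=\kappa\,b,
\end{equation}
where $\kappa=2W^2-2c^2/W^2$. Moreover,
\begin{equation*}
s=\int_0^{\tanh\rho}\frac{\dd y}{\sqrt{(1-y^2)(y^2+c^2)}}=\operatorname{arcsinh}\Big(\frac{\tanh\rho}{c}\Big)+O(1).
\end{equation*}
Writing $d=s_\infty-|s|$, it follows that
\begin{equation}\label{eq:sizes}
s_\infty=L+O(1),\qquad \mu\asymp e^{-2|s|},\qquad W/V\asymp e^{-d},\qquad 1/V\asymp\min\{d,1\}.
\end{equation}

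\begin{defin}
The \emph{multigraph} of a function $v$, defined on an open subset of $\Pi$, is the surface parametrized by $w\mapsto\big(\rho(s),\theta,c\,(\theta+v(w))\big)$.
\end{defin}

All multigraphs below are given by functions that are \emph{even in $s$}, hence they are invariant under the half-turn $\iota$ around $Z$. The area element of a multigraph is $W^2\sqrt\Lambda\,\dd s\,\dd\theta$, where
\begin{equation*}
\Lambda=1+\mu\,(2v_\theta+v_\theta^2)+\mu(1-\mu)\,v_s^2.
\end{equation*}
The ambient volume element is $SV\dd\rho\,\dd\theta\,\dd z$. Thus, by the first variation formula, the mean curvature (the sum of the principal curvatures) with respect to the upward normal is given, for $s>0$, by
\begin{equation}\label{eq:H}
H=\frac{c\,SV}{W^3}\,\cM(v),\qquad \cM(v)=\frac1{b^2}\left[\partial_s\Big(\frac{b^2v_s}{\sqrt\Lambda}\Big)+V^2\,\partial_\theta\Big(\frac{1+v_\theta}{\sqrt\Lambda}\Big)\right].
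\end{equation}
Expanding the derivatives, we find that $\Lambda^{3/2}\cM(v)=\cL v+\mu\,\cQ_0(v)$, where
\begin{equation}\label{eq:L}
\cL v=\Delta v+\frac{2b'}{b}\,v_s=\frac1b\,(\Delta-\kappa)(b\,v),
\end{equation}
\begin{multline*}
\cQ_0(v)=(2v_\theta+v_\theta^2)\Big(v_{ss}+\Big(\frac{2b'}b+\frac{S}{VW}\Big)v_s\Big)-2(1+v_\theta)\,v_s\,v_{s\theta}\\
+v_s^2\,v_{\theta\theta}+\Big((1-\mu)\frac{2b'}b+(1-2\mu)\frac S{VW}\Big)v_s^3.
\end{multline*}
Consequently,
\begin{equation}\label{eq:M}
\cM(v)=\cL v+\mu\,\cQ(v),\qquad \cQ(v)=\Lambda^{-3/2}\cQ_0(v)+\frac{\Lambda^{-3/2}-1}{\mu}\,\cL v.
\end{equation}

\begin{rem}\label{rem:coefficients}
The coefficients of these operators are controlled uniformly in $c$. For $|s|\ge1$ we have $W\asymp|S|$, so, by \eqref{eq:derivatives}, differentiating a monomial in $S^{\pm1},V^{\pm1},W^{\pm1}$ costs at most a factor $O(V)$. In particular, $b'/b=O(V)$ there. On $|s|\le2$, the function $S/c$ converges smoothly to $\sinh s$ as $c\to0$, so $b'/b-1/s$ is an odd function that is bounded with all its derivatives. Hence, if even functions of $s$ are regarded as radial functions on $\R^3$, then near $s=0$ the operator $\cL$ is the Laplacian of $\R^3\times\R$ plus a first order term with uniformly smooth coefficients. The maximum principle and Schauder estimates~\cite{GT} are therefore available across the axis.
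\end{rem}

\subsection{Uniform estimates}
For $w\in\Pi$, let $|f|_{k,w}$ be the $C^{k,\alpha}$-norm of $f$ on the disk with center $w$ and radius $r_0/V(s)$, after rescaling this disk to unit size. Here, $r_0>0$ is a small fixed constant, so that the disk of twice that radius lies in $\Pi$, see \eqref{eq:sizes}. Consider the weight
\begin{equation*}
\omega=V^{-1/2}\Big(\frac\mu L+\frac{e^{-d/R}}{R^2}\Big),
\end{equation*}
and the following norms on functions that are even in $s$:
\begin{equation*}
\|\varphi\|_*=\sup_{w\in\Pi}V^{5/2}\,|\varphi|_{2,w},\qquad \|f\|_\omega=\sup_{w\in\Pi}\omega^{-1}|f|_{0,w}.
\end{equation*}

\begin{prop}\label{prop:linear}
If $\|f\|_\omega<\infty$, then the equation $\cL\varphi=f$ has a unique even solution $\varphi=\cG f$ with $\|\varphi\|_*<\infty$, and $\|\cG f\|_*\lesssim\|f\|_\omega$.
\end{prop}

\begin{proof}
The even function given for $s\ge0$ by
\begin{equation*}
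B(s)=\int_s^{s_\infty}\frac1{b^2(\sigma)}\Big(\int_0^\sigma b^2\omega\Big)\dd\sigma
\end{equation*}
is positive and satisfies $\cL B=-\omega$. Since $b$ is increasing, \eqref{eq:sizes} gives
\begin{equation*}
|B'(s)|\le\int_0^s\omega\lesssim \frac1L+\frac{e^{-d/R}}{R},
\end{equation*}
and hence $B\lesssim1$. Where $d\ge1$ we have $b\lesssim1$, and where $d\le1$ we have $b\asymp1/d$ and $\omega\lesssim d^{1/2}$. Thus $|B'|\lesssim d^{3/2}$ for $d\le1$. Altogether, $B\lesssim V^{-5/2}$.

Solve the Dirichlet problem for $\cL\varphi=f$, with zero boundary values, on an exhaustion of $\{|s|<s_\infty\}\subset\R^3\times\R$ by smooth rotationally symmetric domains. By the maximum principle, the solutions are radial and bounded by $\|f\|_\omega B$. After rescaling by $V$, the operator $V^{-2}\cL$ has uniformly controlled coefficients, by Remark~\ref{rem:coefficients}, and $V^{-2}\omega\lesssim V^{-5/2}$. By Schauder estimates, a subsequence converges to a solution with the desired bound.

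As to uniqueness, let $B_1>0$ be defined like $B$, with $\omega$ replaced by $1$. Then $\cL(\theta^2+2B_1)=0$. If $\cL\varphi=0$ and $\|\varphi\|_*<\infty$, the maximum principle gives $|\varphi|\le\epsilon\,(\theta^2+2B_1)$ for all $\epsilon>0$, so $\varphi=0$.
\end{proof}

\begin{lem}\label{lem:quadratic}
Assume that
\begin{equation}\label{eq:ballphi}
\|\varphi\|_*\le\frac1{L\sqrt R}.
\end{equation}
Then $\|\mu\,\cQ(\varphi)\|_\omega\lesssim L\,\|\varphi\|_*^2$. If, in addition, $\cM(\varphi)=0$ for all sufficiently large $|\theta|$, then $\varphi(\,\cdot+iT)\to0$ in $C^2_{\mathrm{loc}}(\Pi)$ as $T\to\pm\infty$.
\end{lem}

\begin{proof}
In the norms $|\cdot|_{0,w}$, the first derivatives of $\varphi$ are $O\big(V^{-3/2}\|\varphi\|_*\big)$, while its second derivatives and $(b'/b)\varphi_s$ are $O\big(V^{-1/2}\|\varphi\|_*\big)$. Near the axis, this uses that $\varphi_s/s=\int_0^1\varphi_{ss}(ts,\theta)\,\dd t$. Hence $|\cQ(\varphi)|_{0,w}\lesssim V^{-1/2}\|\varphi\|_*^2$, which proves the first claim. Any subsequential limit $\varphi_\infty$ of the translates satisfies \eqref{eq:ballphi} and $\cM(\varphi_\infty)=0$ on all of $\Pi$. By Proposition~\ref{prop:linear}, $\|\varphi_\infty\|_*\lesssim L\|\varphi_\infty\|_*^2\le R^{-1/2}\|\varphi_\infty\|_*$, so $\varphi_\infty=0$ if $c$ is small.
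\end{proof}

\section{Balanced configurations}\label{sec:balanced}
Up to the half-turn $\iota$, the sheet of $\mathsf H_c$ lying immediately above the point with coordinate $w$ is the one through $w+i\pi$. A neck therefore corresponds to a pair of points $w_j$ and $w_j+i\pi$. As we shall see in Section~\ref{sec:approximate}, two such pairs interact through the odd function
\begin{equation*}
K(w)=\frac1{w+i\pi}+\frac1{w-i\pi}-\frac2w=-\frac{2\pi^2}{w\,(w^2+\pi^2)}.
\end{equation*}

\begin{defin}
A configuration of points $w_j=t_j+i\theta_j$, $1\le j\le g$, is \emph{balanced} if all of the following \emph{forces} vanish:
\begin{equation}\label{eq:forces}
F_j=1-e^{2t_j}+\sum_{l\ne j}K(w_j-w_l).
\end{equation}
\end{defin}

The forces are invariant under translations in $\theta$, and their sum is real, because $K$ is odd. Accordingly, we normalize $\theta_1=0$ and consider the map
\begin{equation*}
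F=(\Re F_1,F_2,\dots,F_g)\in\R\times\C^{g-1},
\end{equation*}
whose zeros are exactly the normalized balanced configurations. Write
\begin{equation*}
w_{j+1}-w_j=\xi_j+i\eta_j,\qquad 1\le j<g,
\end{equation*}
and fix $\epsilon_0>0$ such that $|K(w)|>g+1$ for $0<|w-i\pi|\le\epsilon_0$. The set of \emph{staircases} is the bounded open set $\cD\subset\R\times\C^{g-1}$ defined by
\begin{equation*}
-2g<t_1<1,\qquad 0<\xi_j<\tfrac32,\qquad 3<\eta_j<5,\qquad |\xi_j+i\eta_j-i\pi|>\epsilon_0.
\end{equation*}
The $2g$ points $w_j$ and $w_j+i\pi$ are pairwise distinct for every configuration in $\overline\cD$, so $F$ is smooth on $\overline\cD$.

\begin{prop}\label{prop:degree}
The map $F$ has no zeros on $\partial\cD$, and $\deg(F,\cD,0)=\pm1$.
\end{prop}

\begin{proof}
For $0\le\lambda\le1$, let $F^\lambda$ be obtained by multiplying the terms of \eqref{eq:forces} with $|j-l|\ge2$ by $\lambda$. Consider a zero of $F^\lambda$ in $\overline\cD$. The sum of the forces is still real, so all of them vanish. Adding them, we get $\sum e^{2t_j}=g$. Since $t_1\le t_j\le t_1+\frac32g$, it follows that $-\frac32g\le t_1\le0$. Adding only the first $j<g$ forces, we get
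\begin{equation}\label{eq:partial}
P_j:=\sum_{l\le j}\big(1-e^{2t_l}\big)=K(\xi_j+i\eta_j)+T_j,\qquad T_j=\lambda\!\!\sum_{\substack{l\le j<l'\\ l'-l\ge2}}\!\!K(w_{l'}-w_l).
\end{equation}
Set $n=\min\{j,g-j\}$. We claim that
\begin{equation}\label{eq:PT}
n\tanh\xi_j\le P_j\le g,\qquad |T_j|\le\tfrac15\min\{n,3\}.
\end{equation}
Indeed, let $X$ be the average of $e^{2t_1},\dots,e^{2t_j}$. Each of the remaining $e^{2t_l}$ is at least $e^{2\xi_j}X$, so $X\le g/\big(j+(g-j)e^{2\xi_j}\big)$, and
\begin{equation*}
P_j=j\,(1-X)\ge\frac{e^{2\xi_j}-1}{\frac1{g-j}+\frac1j\,e^{2\xi_j}}\ge n\tanh\xi_j.
\end{equation*}
The bound $P_j\le g$ is obvious. Next, at most $\min\{m,n\}$ terms of $T_j$ have $l'-l=m$. For each of them $\Im(w_{l'}-w_l)\ge3m$, hence
\begin{equation*}
|K(w_{l'}-w_l)|\le\frac{2\pi^2}{3m\,(9m^2-\pi^2)}\le\frac{4}{5m\,(m^2-1)}.
\end{equation*}
Since $\sum_{m\ge2}\frac1{m(m^2-1)}=\frac14$ and $\sum_{m\ge2}\frac1{m^2-1}=\frac34$, this proves \eqref{eq:PT}.

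We now exclude the remaining faces of $\partial\cD$, writing $K_j=K(\xi_j+i\eta_j)$.
\begin{itemize}
\item[(a)] If $|\xi_j+i\eta_j-i\pi|=\epsilon_0$, then $|K_j|>g+1$, against \eqref{eq:partial} and \eqref{eq:PT}.

\item[(b)] If $\xi_j=\frac32$, then $|K_j|\le2\pi^2/(1.5\cdot3.3\cdot6)<0.7$. On the other hand, $|K_j|\ge P_j-|T_j|\ge0.9\,n-0.2\,n\ge0.7$.

\item[(c)] Suppose that $\eta_j=5$, or that $\xi_j=0$ and $\eta_j>\pi$. In both cases, $\eta_j>(\pi^2+3\xi_j^2)^{1/2}$. For $\eta>0$, the sign of $\Im K(\xi+i\eta)$ is that of $\pi^2+3\xi^2-\eta^2$. The function $(\pi^2+3\xi^2)^{1/2}$ is $\sqrt3$-Lipschitz, and $\eta_l\ge\sqrt3\,\xi_l$ for all $l$. Thus, every difference $w_{l'}-w_l=\xi+i\eta$ with $l\le j<l'$ satisfies $\eta>(\pi^2+3\xi^2)^{1/2}$. It follows that $\Im(K_j+T_j)<0$, but $P_j$ is real.

\item[(d)] If $\xi_j=0$ and $3\le\eta_j<\pi$, then $\Im K_j=2\pi^2/\big(\eta_j(\pi^2-\eta_j^2)\big)>7>|T_j|$, which is impossible for the same reason.

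\item[(e)] If $\eta_j=3$, then
\begin{equation*}
|T_j|\ge\Im K_j\ge\frac{\pi-3}{\xi_j^2+(\pi-3)^2}+\frac6{\xi_j^2+9}-\frac1{\pi+3}.
\end{equation*}
The right-hand side decreases in $\xi_j$. It is larger than $0.61$ at $\xi_j=0.9$, and larger than $0.43$ at $\xi_j=1.5$. By \eqref{eq:PT}, we must have $\xi_j>0.9$ and $n\ge3$, hence $P_j\ge3\tanh0.9>2.1$. However, $|K_j|+|T_j|\le2\pi^2/(0.9\cdot3\cdot6)+0.6<1.9$.
\end{itemize}
Therefore, no $F^\lambda$ vanishes on $\partial\cD$, and it suffices to compute the degree of $F^0$.

After an invertible linear change in the target, the imaginary components of $F^0$ become $\Im K_j$, $1\le j<g$. The function $\Im K_j$ vanishes in $\cD$ exactly when $\eta_j=(\pi^2+3\xi_j^2)^{1/2}$. At such points, its derivative with respect to $\eta_j$ is nonzero, and $K_j=\pi^2/\big(\xi_j(4\xi_j^2+\pi^2)\big)$, which is a decreasing function of $\xi_j$. Once the $\eta_j$ are eliminated in this way, the real components of $F^0$ form the gradient of
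\begin{equation*}
\sum_{j=1}^g\Big(t_j-\frac{e^{2t_j}}2\Big)+\sum_{j=1}^{g-1}\log\frac{\xi_j}{\sqrt{4\xi_j^2+\pi^2}},\qquad \xi_j=t_{j+1}-t_j.
\end{equation*}
On the convex set $\{t_1<\dots<t_g\}$, this function has negative definite Hessian, and it tends to $-\infty$ at the boundary and at infinity. So it has a unique critical point, which is nondegenerate. At this point, $\sum e^{2t_j}=g$ and $\tanh\xi_j\le P_j=K_j\le g$. This gives $\xi_j<\frac32$, and then all the other inequalities that define $\cD$. Thus, $F^0$ has exactly one zero in $\cD$, and it is nondegenerate.
\end{proof}

\begin{example}
For $g=1$, the balanced staircase is $w_1=0$. For $g=2$, it is determined by $e^{2t_1}+e^{2t_2}=2$, $\eta_1^2=\pi^2+3\xi_1^2$ and $\xi_1(4\xi_1^2+\pi^2)\tanh\xi_1=\pi^2$.
\end{example}

\begin{rem}
The term $e^{2t_j}$ in \eqref{eq:forces} is the contribution of the ambient curvature. Without it, the sum of the forces would equal $g$, and no configuration would be balanced.
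\end{rem}

\section{Approximate solutions}\label{sec:approximate}
The finite-dimensional parameters of our construction are
\begin{equation*}
p=(k_1,\dots,k_g,w_1,\dots,w_g)\in\overline U,\qquad U=\left]\tfrac12,2\right[^{\,g}\times\cD.
\end{equation*}
Let $s_*>0$ be defined by $2L\,S(s_*)^2=1$, and set
\begin{equation*}
q_j^-=s_*+w_j,\qquad q_j^+=s_*+w_j+i\pi,\qquad E_j=\frac{\pi k_j}{2L}.
\end{equation*}
We denote by $S_j,V_j,V_j',b_j,\kappa_j$ the values of these functions at $s=s_*+t_j$. At bounded distance from $s_*$, we have $S'/S=1+O(1/L)$ and $b=1+O(1/L)$, with $b'=O(1/L)$. In particular,
\begin{equation}\label{eq:atnecks}
2L\,S_j^2=e^{2t_j}+o(1),\qquad 2L\,V_j'=e^{2t_j}+o(1),\qquad V_j=1+o(1).
\end{equation}
By \eqref{eq:sizes}, $d(s_*)=2R+O(1)$. Hence, on the disk $|w-s_*|\le R+2$, we have
\begin{equation}\label{eq:bigdisk}
\omega\gtrsim R^{-2},\qquad b\asymp1,\qquad \kappa=O(L^{-1/2}),\qquad \mu=O^*(c^2),
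\end{equation}
and the last two bounds also hold for derivatives.

Fix a small $r>0$, independent of $c$, such that the points $q_j^\pm$ are at mutual distance larger than $10r$ for all $p\in\overline U$. Near $q_j^\pm$, we use the coordinate $x=w-q_j^\pm$. Fix also a smooth function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $\left[2,+\infty\right[$, and let $\chi_t(x)=\chi(|x|/t)$. Estimates such as $f=O^*(|x|^2)$ on $\delta\le|x|\le4r$ are meant in scale-invariant H\"older norms, that is, in the $C^{2,\alpha}$-norm of $f(t\,\cdot)$ on annuli of unit size ($C^{0,\alpha}$ for mean curvature terms). Functions on $\Pi$ are described for $s\ge0$, and extended evenly.

\subsection{Singular multigraphs}
Define
\begin{equation*}
\Psi(w)=\frac{\chi_{R/2}(w-s_*)}{b}\,G(w),\qquad G(w)=\sum_{j=1}^gE_j\,b_j\big(\Gamma_j(w-q_j^+)-\Gamma_j(w-q_j^-)\big),
\end{equation*}
where $\Gamma_j(x)=\big(1+\frac14\kappa_j|x|^2\chi_r(x)\big)\log|x|$.

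\begin{lem}\label{lem:outer}
The function $\cL\Psi$, computed away from the points $q_j^\pm$, extends to a H\"older continuous function on $\Pi$, and $\|\cL\Psi\|_\omega\lesssim1/(LR)$. Moreover, if $\varphi$ satisfies \eqref{eq:ballphi}, then on the annulus $\delta\le|x|\le4r$ around $q_j^\pm$,
\begin{equation}\label{eq:outerexp}
\Psi+\varphi=\pm E_j\frac{V_j}V\log|x|+A_j^\pm+\langle B_j^\pm,x\rangle+O^*(|x|^2).
\end{equation}
Here, $A_j^\pm\in\R$ and $B_j^\pm\in\C$ are $O(1/L)$, depend continuously on $p$ and on $\varphi\in C^1_{\mathrm{loc}}(\Pi)$, and satisfy
\begin{equation}\label{eq:Bdiff}
\overline{B_j^+-B_j^-}=-\sum_{l\ne j}E_l\,K(w_j-w_l)+o(1/L).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:L}, $b\,\cL\Psi=(\Delta-\kappa)(\chi_{R/2}\,G)$. For $0<|x|<r$,
\begin{equation*}
(\Delta-\kappa)\Gamma_j=\kappa_j+(\kappa_j-\kappa)\log|x|-\tfrac14\kappa\,\kappa_j|x|^2\log|x|,
\end{equation*}
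which extends to a $C^{0,\alpha}$-function across $x=0$. By \eqref{eq:bigdisk}, the local $C^{0,\alpha}$-norms of $(\Delta-\kappa)G$ are $O(L^{-3/2})$ on $|w-s_*|\le R$. The singularities of $G$ come in opposite pairs, so its derivatives of order $k$ are $O(L^{-1}R^{-1-k})$ on $R/2\le|w-s_*|\le R$. Thus, the terms containing derivatives of the cutoff are $O(L^{-1}R^{-3})$. As $\omega\gtrsim R^{-2}$ on the support of $\Psi$, the first claim follows.

Let $A_j^\pm$ and $B_j^\pm$ be the value and the gradient at $q_j^\pm$ of $\Psi+\varphi\mp E_j(b_j/b)\Gamma_j(x)$. This function is $O(1/L)$ in $C^{2,\alpha}$ on $|x|\le4r$. Since $b=V\sqrt{1-\mu}$ and $\mu=O^*(\delta^8)$, Taylor's formula gives \eqref{eq:outerexp}. The conjugate of the gradient of $\log|x|$ is $1/x$, and $\nabla\varphi=o(1/L)$. Hence, up to $o(1/L)$,
\begin{equation*}
\overline{B_j^\pm}=-\frac{E_j}{i\pi}\pm\sum_{l\ne j}E_l\Big(\frac1{w_j-w_l}-\frac1{w_j-w_l\pm i\pi}\Big),
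\end{equation*}
and \eqref{eq:Bdiff} follows by subtraction.
\end{proof}

\subsection{Catenoidal necks}
Given $p$ and $\varphi$ as above, set
\begin{equation*}
\varepsilon_j=c\,V_jE_j,\qquad \ell_j=\log\frac{2S_j}{\varepsilon_j},\qquad h_j=\frac{A_j^++A_j^-}2,\qquad \tau_j=\frac{B_j^++B_j^-}2,
\end{equation*}
and $z_j=c\,(\theta_j+\frac\pi2+h_j)$. Note that $\ell_j=L+O(\log L)$. We use $(x,z)$ as coordinates on the \emph{$j$th column}, which consists of the points
\begin{equation*}
\big(\rho(s_*+t_j+\Re x),\ \theta_j+\Im x,\ z\big),\qquad |x|<5r,\ z\in\R.
\end{equation*}
The multigraph of an even function $v$ meets this column in a sequence of graphs over the $x$-disk. We call \emph{lower} and \emph{upper sheet} the two consecutive ones given by
\begin{equation}\label{eq:sheets}
z=c\,\big(\theta_j+\Im x+v(q_j^-+x)\big),\qquad z=c\,\big(\theta_j+\pi+\Im x+v(q_j^++x)\big).
\end{equation}
The first belongs to the half $s>0$ of the multigraph, and the second to the half $s<0$.

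Let $(y,\zeta)\in\C\times\R$ be coordinates of the ball model centered at the point $x=0$, $z=z_j$, in which the metric is $\big(1-\frac14(|y|^2+\zeta^2)\big)^{-2}(|\dd y|^2+\dd\zeta^2)$ and the coordinate axes point along $\partial_\rho$, $\partial_\theta$ and $\partial_z$. Take the Euclidean catenoid
\begin{equation}\label{eq:catenoid}
\R\times S^1\ni(\sigma,\vartheta)\longmapsto\varepsilon_j\big(e^{i\vartheta}\cosh\sigma,\ \sigma\big),
\end{equation}
and apply to it the smallest rotation that carries the plane $\zeta=0$ to the plane $\zeta=\frac{cV_j}{S_j}\langle i+\tau_j,y\rangle$. Let $C_j$ be the compact annulus, containing the waist, that is cut out from the resulting surface by $|x|\le4r$. We keep $(\sigma,\vartheta)$ as coordinates on $C_j$, and set $\lambda=\varepsilon_j\cosh\sigma$. The quantities $\lambda$ and $c\cosh\sigma$ are comparable up to powers of $L$, and so is $|x|$ wherever $|x|\ge\delta$.

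\begin{lem}\label{lem:inner}
The part of $C_j$ where $|x|\ge\delta$ consists of two graphs of the form \eqref{eq:sheets}, with $v(q_j^\pm+x)$ replaced by
\begin{equation*}
v_j^\pm(x)=h_j\mp\frac\pi2+\langle\tau_j,x\rangle\pm E_j\left(\frac{V_j}V\log|x|+\ell_j+\Big(\frac{V_j}2-\frac{\ell_jV_j'}{V_j}\Big)\Re x\right)+O^*(|x|^2).
\end{equation*}
\end{lem}

\begin{proof}
The angle of rotation and $\varepsilon_j$ are $O^*(c)$, so the two ends of $C_j$ are the graphs
\begin{equation}\label{eq:ends}
\zeta=\pm\varepsilon_j\log\frac{2|y|}{\varepsilon_j}+\frac{cV_j}{S_j}\langle i+\tau_j,y\rangle+O^*\big(c^3|y|^{-2}\big).
\end{equation}
The totally geodesic plane $z=z_j$ is the plane $\zeta=0$, and we denote by $y(x)$ the change of coordinates on it. By the reflection symmetry in this plane,
\begin{equation}\label{eq:charts}
y=y(x)+O\big((z-z_j)^2\big),\qquad \zeta=\big(1-\tfrac14|y(x)|^2\big)V\,(z-z_j)+O\big(|z-z_j|^3\big).
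\end{equation}
To compute $y(x)$, write $\tanh(\rho/2)\,e^{i(\theta-\theta_j)}=a\,e^{\hat x}$, where $a$ is the value of $\tanh(\rho/2)$ at $x=0$. Then $\dd\hat x=(W/S)\,\dd s+i\,\dd\theta$, so $\hat x=x+O^*(c^2|x|)$, and
\begin{equation*}
y(x)=\frac{2a\,(e^{\hat x}-1)}{1-a^2e^{\hat x}}=S_j\,\hat x\,\big(1+\tfrac12V_j\,\hat x+O(|\hat x|^2)\big).
\end{equation*}
For $|x|\ge\delta$ we have $c^2|x|^{-2}\le|x|^2$. Thus, solving \eqref{eq:ends} for $z-z_j=O^*(c)$, we obtain
\begin{equation*}
\frac{z-z_j}c=\pm E_j\frac{V_j}V\Big(\log|x|+\ell_j+\frac{V_j}2\Re x\Big)+\langle i+\tau_j,x\rangle+O^*(|x|^2).
\end{equation*}
It remains to use that $V_j/V=1-(V_j'/V_j)\Re x+O(|x|^2)$, and to compare with \eqref{eq:sheets}.
\end{proof}

In order to perturb $C_j$, we use the chart $\big(y(x),V_j(z-z_j)\big)$, in which the orbits of $\partial_z$ are vertical lines. Let $\nu$ be the vector field along $C_j$ whose components in this chart are
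\begin{equation*}
\nu=\chi\Big(\frac{\cosh\sigma}L\Big)\Big(-\frac{e^{i\vartheta}}{\cosh\sigma},\tanh\sigma\Big)+\Big(1-\chi\Big(\frac{\cosh\sigma}L\Big)\Big)(0,\operatorname{sign}\sigma).
\end{equation*}
For a function $f$ on $C_j$, let $C_j[f]$ be the surface obtained by adding $cf\nu$ to $C_j$ in this chart. Let $\cH_j(f)$ be $\lambda^2/c$ times its mean curvature, with respect to the unit normal close to $\nu$. Where $|x|\ge\delta$, the field $\nu$ is vertical, so $C_j[f]$ is given by $v=v_j^\pm\pm f/V_j$. There, by \eqref{eq:H},
\begin{equation}\label{eq:HM}
\cH_j(f)=\pm\gamma\,\cM(v),\qquad \gamma=\lambda^2SV/W^3=O^*(|x|^2).
\end{equation}
Finally, let $\cJ=\partial_\sigma^2+\partial_\vartheta^2+2\cosh^{-2}\sigma$, and denote by $|f|_{k,\sigma}$ the $C^{k,\alpha}$-norm of $f$ on the part of its domain that lies in $[\sigma-1,\sigma+1]\times S^1$.

\begin{lem}\label{lem:neckoperator}
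We have $|\cH_j(0)|_{0,\sigma}=O^*(\lambda^2)$. If $|f_1|_{2,\sigma}$ and $|f_2|_{2,\sigma}$ are $O^*(\lambda)$, then
\begin{equation*}
\big|\cH_j(f_1)-\cH_j(f_2)-\cJ(f_1-f_2)\big|_{0,\sigma}\le o(1)\,|f_1-f_2|_{2,\sigma}.
\end{equation*}
\end{lem}

\begin{proof}
The annulus $C_j$ is minimal for the Euclidean metric of the ball. By the formula for conformal changes of metric, its hyperbolic mean curvature is, up to sign, its Euclidean support function $\varepsilon_j(\sigma\tanh\sigma-1)=O^*(c)$. This proves the first claim.

For the second, fix $\sigma$ and dilate the chart by $1/\lambda$. Note that $\lambda\lesssim L^{-1/2}$ on $C_j$, and recall \eqref{eq:charts}. Along the band $[\sigma-1,\sigma+1]\times S^1$, the rescaled ambient metric, the parametrization of $C_j$ and the field $\nu$ differ by $o(1)$ in $C^4$ from, respectively, the Euclidean metric, the rescaled catenoid \eqref{eq:catenoid} and its unit normal. These models have bounded geometry, uniformly in $\sigma$, and the rescaled displacements $cf_1/\lambda$ and $cf_2/\lambda$ are $o(1)$ in $C^{2,\alpha}$. Mean curvature is a smooth function of the $2$-jet of the immersion and the $1$-jet of the metric. Hence, along the segment from $f_2$ to $f_1$, the derivative of $\cH_j$ differs by $o(1)$ from $\lambda^2$ times the Jacobi operator of \eqref{eq:catenoid}, which is $\cJ$.
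\end{proof}

On the entire cylinder $\R\times S^1$, we use the norms
\begin{equation*}
\|f\|_{k}=\sup_{\sigma\in\R}\,(c\cosh\sigma)^{-3/2}\,|f|_{k,\sigma},\qquad k=0,2.
\end{equation*}

\begin{lem}\label{lem:catinverse}
The kernel of $\cJ$ in the space $\{\|\psi\|_2<\infty\}$ is finite-dimensional. If $\|f\|_0<\infty$, then $\cJ\psi=f$ has a unique solution $\psi=\cG_0f$ in this space that is orthogonal to the kernel in $L^2([-1,1]\times S^1)$, and $\|\cG_0f\|_2\lesssim\|f\|_0$.
\end{lem}

\begin{proof}
The factor $c$ plays no role in this statement. The coefficients of $\cJ$ converge exponentially to those of the flat Laplacian, whose indicial roots are the integers. By the theory of elliptic operators on manifolds with cylindrical ends \cite{LM,MP}, $\cJ$ is Fredholm between the above spaces, and its cokernel is isomorphic to the space of solutions of $\cJ\psi=0$ that are $O(e^{-3|\sigma|/2})$. The Fourier modes of order $|k|\ge2$ of such a solution vanish, by the maximum principle. Those of order $|k|\le1$ solve an ordinary differential equation that has no nonzero solution decaying faster than $e^{-|\sigma|}$. Hence, $\cJ$ is surjective. By unique continuation, the orthogonality condition defines a closed complement of the kernel.
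\end{proof}

\subsection{Joining the pieces}
By Lemmas~\ref{lem:outer} and~\ref{lem:inner}, on $\delta\le|x|\le4r$ we have
\begin{equation}\label{eq:mismatch}
v_j^\pm-(\Psi+\varphi)=\pm\big(a_j+\langle e_j,x\rangle\big)+O^*(|x|^2),
\end{equation}
where the \emph{mismatches} $a_j\in\R$ and $e_j\in\C$ are
\begin{equation*}
a_j=E_j\ell_j-\frac\pi2-\frac{A_j^+-A_j^-}2,\qquad e_j=E_j\Big(\frac{V_j}2-\frac{\ell_jV_j'}{V_j}\Big)-\frac{B_j^+-B_j^-}2.
\end{equation*}
It follows from \eqref{eq:atnecks} and \eqref{eq:Bdiff} that
\begin{equation}\label{eq:limitmismatch}
\begin{aligned}
\tfrac2\pi\,a_j&=k_j-1+o(1),\\
\tfrac{4L}\pi\,\overline{e_j}&=k_j\big(1-e^{2t_j}\big)+\sum_{l\ne j}k_l\,K(w_j-w_l)+o(1).
\end{aligned}
\end{equation}
This is how the forces \eqref{eq:forces} enter the problem. Let $v_0$ be the function that equals
\begin{equation*}
\Psi+\varphi\pm\chi_r(x)\big(a_j+\langle e_j,x\rangle\big)
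\end{equation*}
on the disk $|x|\le4r$ around $q_j^\pm$, and equals $\Psi+\varphi$ elsewhere. Define a function $u_j$ on $C_j$ by $u_j=\pm V_j(1-\chi_\delta)(v_0-v_j^\pm)$ on the two graphs $|x|\ge\delta$, and $u_j=0$ elsewhere. By \eqref{eq:mismatch}, $u_j=O^*(|x|^2)$.

\begin{defin}\label{def:surface}
Let $p\in\overline U$, let $\varphi$ satisfy \eqref{eq:ballphi}, and let $\psi=(\psi_1,\dots,\psi_g)$ be functions on $\R\times S^1$ with
\begin{equation}\label{eq:ballpsi}
\|\psi_j\|_2\le\delta^{1/4}.
\end{equation}
The immersed $C^{2,\alpha}$-surface $\Sigma(p,\varphi,\psi)$ is the union of:
\begin{itemize}
\item the multigraph of $v_0$ over the complement in $\Pi$ of the disks of radius $4r$ around the points $q_j^\pm$ and around their reflections across $s=0$;
\item the $g$ annuli $C_j[u_j+\chi_{2r}\psi_j]$ and their images under $\iota$.
\end{itemize}
\end{defin}

These pieces fit together. Indeed, outside the regions $|x|<\delta$, the surface is the multigraph of a single even function $v$. This function equals $v_0\pm\chi_{2r}\psi_j/V_j$ on the annulus $2\delta\le|x|\le4r$ around $q_j^\pm$, and equals $v_0$ outside the disks of radius $4r$. The error on the $j$th neck is measured by
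\begin{equation}\label{eq:N}
N_j=\cH_j(u_j+\chi_{2r}\psi_j)\mp\gamma\,(1-\chi_\delta)\,\cL v_0.
\end{equation}

\begin{lem}\label{lem:neckerror}
We have $\|\chi_r\,(\cJ\psi_j-N_j)\|_0=o(\delta^{1/4})$, where the function is extended by zero to $\R\times S^1$.
\end{lem}

\begin{proof}
First, let $\psi_j=0$. Where $|x|\le\delta$, we have $N_j=\cH_j(0)=O^*(\lambda^2)$. The same bound holds on $\delta\le|x|\le2\delta$, by Lemma~\ref{lem:neckoperator}, since $u_j=O^*(\delta^2)$, $\gamma=O^*(\delta^2)$ and $\cL v_0=O^*(1)$ there. On $|x|\ge2\delta$, equations \eqref{eq:M} and \eqref{eq:HM} give
\begin{equation*}
N_j=\pm\gamma\,\mu\,\cQ(v_0)=O^*\big(|x|^2\,c^2\,|x|^{-4}\big)=O^*(\delta^6).
\end{equation*}
Therefore, $\|\chi_rN_j\|_0=O^*(\delta^{1/2})$ in this case. By Lemma~\ref{lem:neckoperator} and \eqref{eq:ballpsi}, a general $\psi_j$ changes $\chi_r(\cJ\psi_j-N_j)$ by $o(\delta^{1/4})$ in this norm.
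\end{proof}

\section{Exact solutions}\label{sec:exact}
We now show that one of the surfaces $\Sigma(p,\varphi,\psi)$ is minimal. This is done in two steps. A degree argument solves all the equations but one, and the last equation follows from the screw motion symmetry.

\subsection{Solving all equations but one}
Let $\beta$ be the even function that equals $\pm\cL(\chi_r\Im x)$ on the disk $|x|\le4r$ around $q_1^\pm$, and vanishes elsewhere on $s\ge0$. Since $\cL$ annihilates affine functions of $\theta$, the function $\beta$ is supported where $r\le|x|\le2r$.

\begin{prop}\label{prop:allbutone}
For all sufficiently small $c$, there exist $(p,\varphi,\psi)$ as in Definition~\ref{def:surface} and a real number $e=o(1/L)$ such that:
\begin{itemize}
\item[(a)] $a_j=0$ and $k_j=1+o(1)$ for all $j$, $e_j=0$ for $j\ge2$, and $e_1=ie$;
\item[(b)] $\Sigma(p,\varphi,\psi)$ is minimal on the part $|x|\le r$ of each neck, and satisfies $\cM(v)=e\,\beta$ elsewhere.
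\end{itemize}
\end{prop}

\begin{proof}
Let $\cK$ be the set of pairs $(\varphi,\psi)$ satisfying \eqref{eq:ballphi} and \eqref{eq:ballpsi}, with the topology of $C^2$-convergence on compact sets. It is convex and, by the Arzel\`a-Ascoli theorem, compact. On $\cK$, this topology is induced by the norm $\sup e^{-|\theta|}|\varphi|+\sum_j\sup e^{-2|\sigma|}|\psi_j|$, so we may regard $\cK$ as a subset of a Banach space. Let $\chi^*$ be the even function that equals $1-\chi_{r/2}(x)$ on the disk $|x|\le r$ around each $q_j^\pm$, and equals $1$ elsewhere on $s\ge0$. Define $\mathcal T(\varphi,\psi,p)=(\widetilde\varphi,\widetilde\psi)$ by
\begin{equation*}
\widetilde\varphi=-\cG\Big(\cL\Psi+\chi^*\big(\cM(v)-\cL v_0\big)\Big),\qquad \widetilde\psi_j=\cG_0\big(\chi_r\,(\cJ\psi_j-N_j)\big).
\end{equation*}

We claim that $\mathcal T$ maps $\cK\times\overline U$ to $\cK$. By Lemmas~\ref{lem:catinverse} and~\ref{lem:neckerror}, $\widetilde\psi$ satisfies \eqref{eq:ballpsi}. As to $\widetilde\varphi$, write
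\begin{equation*}
\cM(v)-\cL v_0=\cL(v-v_0)+\mu\,\cQ(v).
\end{equation*}
On the part of the support of $\chi^*$ where $|w-s_*|\le R+2$, the first term is $O^*(\delta^{1/4})$ and the second is $O^*(c^2)$, while $\omega\gtrsim R^{-2}$. Where $|w-s_*|\ge R$, we have $v=v_0=\varphi$, and Lemma~\ref{lem:quadratic} applies. Together with Proposition~\ref{prop:linear} and Lemma~\ref{lem:outer}, this gives
\begin{equation*}
\|\widetilde\varphi\|_*\lesssim\frac1{LR}+O^*(\delta^{1/4})+L\,\|\varphi\|_*^2\lesssim\frac1{LR}.
\end{equation*}
Hence, $\widetilde\varphi$ satisfies \eqref{eq:ballphi} if $c$ is small, proving the claim.

The map $\mathcal T$ is continuous. Indeed, along a convergent sequence in $\cK\times\overline U$, the arguments of $\cG$ and $\cG_0$ converge locally uniformly. The images lie in the compact set $\cK$, and every limit point of them is the image of the limit, by the uniqueness statements in Proposition~\ref{prop:linear} and Lemma~\ref{lem:catinverse}.

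Now consider the continuous map $\Phi\colon\cK\times\overline U\to\R^g\times\R\times\C^{g-1}$,
\begin{equation*}
\Phi=\Big(\tfrac2\pi a_1,\dots,\tfrac2\pi a_g,\ \tfrac{4L}\pi\Re e_1,\ \tfrac{4L}\pi\overline{e_2},\dots,\tfrac{4L}\pi\overline{e_g}\Big).
\end{equation*}
By \eqref{eq:limitmismatch}, $\Phi=\Phi_0(p)+o(1)$, where $\Phi_0$ does not depend on $c$. The first $g$ components of $\Phi_0$ are $k_j-1$, and the others coincide with $F$ when these vanish. Thus, the linear homotopy from $\Phi_0$ to $(k_1-1,\dots,k_g-1,F)$ has no zeros on $\partial U$, and $\deg(\Phi_0,U,0)=\pm1$, by Proposition~\ref{prop:degree}. For small $c$, the Proposition in Appendix~\ref{app} provides $(\varphi,\psi,p)$ with $\mathcal T(\varphi,\psi,p)=(\varphi,\psi)$ and $\Phi=0$. This gives (a), with $e=\Im e_1$. Adding the imaginary parts of the second equations in \eqref{eq:limitmismatch}, and using that $K$ is odd and $k_j=1+o(1)$, we see that $e=o(1/L)$.

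It remains to prove (b). The equation $\cJ\psi_j=\chi_r(\cJ\psi_j-N_j)$ gives $N_j=0$ where $|x|\le r$. In particular, $\cM(v)=\cL v_0$ on $\frac r2\le|x|\le r$. The equation $\varphi=\widetilde\varphi$ then says that $\cL(\Psi+\varphi)$ vanishes on $0<|x|\le r$, and equals $\cL v_0-\cM(v)$ elsewhere. On the other hand, $\cL v_0=\cL(\Psi+\varphi)+e\,\beta$, by (a). So $\cM(v)=e\,\beta$ outside the disks $|x|\le r$. Inside them $\cL v_0=0$, and \eqref{eq:N} shows that the mean curvature vanishes.
\end{proof}

\subsection{The last equation}
From now on, $\Sigma=\Sigma(p,\varphi,\psi)$ is the surface given by Proposition~\ref{prop:allbutone}. Outside a compact subset of $\Pi$ we have $v=\varphi$ and $\cM(\varphi)=0$, so the second part of Lemma~\ref{lem:quadratic} applies to $\varphi$.

\begin{prop}\label{prop:noether}
If $c$ is sufficiently small, then $e=0$. Hence, $\Sigma$ is minimal.
\end{prop}

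\begin{proof}
Let $X=\partial_\theta+c\,\partial_z$ be the Killing field that generates the screw motions of $\mathsf H_c$. For $s_1$ close to $s_\infty$ and $T$ large, let $\Sigma'$ be the compact part of $\Sigma$ bounded by the image of the boundary of $[-s_1,s_1]\times[-T,T]$. By the first variation formula, the integral over $\Sigma'$ of the inner product of $X$ with the mean curvature vector equals the flux of $X$ across $\partial\Sigma'$.

Along a multigraph, $X$ is the $\theta$-derivative of the parametrization minus $c\,v_\theta\,\partial_z$. Therefore, the flux of $X$ is the flux, across the boundary of the rectangle, of the planar vector field
\begin{equation*}
(Y^s,Y^\theta)=\left(-\frac{c^2b^2\,v_sv_\theta}{\sqrt\Lambda},\ \ W^2\,\frac{\Lambda-\mu\,(1+v_\theta)\,v_\theta}{\sqrt\Lambda}-W^2\right).
\end{equation*}
We have subtracted the field $(0,W^2)$, whose flux is zero. The terms of first order in $\nabla v$ cancel, so $|Y|\lesssim c^2V^2|\nabla\varphi|^2\lesssim V^{-1}$ on the boundary of the rectangle. For fixed $T$, the flux across the sides $s=\pm s_1$ tends to zero as $s_1\to s_\infty$. The flux across the sides $\theta=\pm T$ then tends to zero as $T\to+\infty$, by Lemma~\ref{lem:quadratic} and dominated convergence. By \eqref{eq:H}, the integrand over $\Sigma'$ is $-c^2b^2\,v_\theta\,\cM(v)\,\dd s\,\dd\theta$ on the multigraph, and it vanishes on the parts $|x|\le r$ of the necks. We conclude that
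\begin{equation}\label{eq:noether}
e\int_{s>0}b^2\,\beta\,v_\theta\,\dd s\,\dd\theta=0.
\end{equation}

On the annulus $r\le|x|\le2r$ around $q_1^\pm$, we have $b^2\beta=\pm\Delta(\chi_r\Im x)+o(1)$. Moreover, up to $o(1/L)$ in $C^1$, the function $v$ is the sum of $\pm E_1\log|x|$ and a function of size $O(1/L)$ that is harmonic on $|x|<3r$. Here, we use \eqref{eq:ballphi}, \eqref{eq:ballpsi} and $e=o(1/L)$. Harmonic functions are orthogonal to $\Delta(\chi_r\Im x)$, while
\begin{equation*}
\int\Delta(\chi_r\Im x)\,\partial_\theta\log|x|=-2\pi\,\partial_\theta(\chi_r\Im x)\big|_{x=0}=-2\pi.
\end{equation*}
Thus, the integral in \eqref{eq:noether} is $-4\pi E_1+o(1/L)$, which is nonzero.
\end{proof}

\subsection{Embeddedness and topology}
We are now ready to finish the proof of the main result.

\begin{proof}[Proof of the Theorem]
By Proposition~\ref{prop:noether}, $\Sigma$ is a minimal immersion of class $C^{2,\alpha}$, hence smooth. By construction, it is invariant under $\iota$. Outside a compact set, it is the multigraph of $\varphi$. Since $|\varphi|\lesssim V^{-5/2}$ and $\varphi(\,\cdot+iT)\to0$ locally uniformly as $T\to\pm\infty$, the displacement $cV|\varphi|$ tends to zero at infinity. So $\Sigma$ is asymptotic to $\mathsf H_c$. In particular, it is proper, and hence complete.

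Let us check that the immersion is injective. The line $s=0$ is mapped bijectively onto $Z$, because $\varphi$ is bounded and $1+\varphi_\theta>0$ there. Next, consider the part of $\Sigma$ outside the regions $|x|<\delta$, which is the multigraph of $v$. On it,
\begin{equation*}
|v|\le\max_jE_j\,\log\tfrac1\delta+o(1)=\tfrac\pi8+o(1).
\end{equation*}
This part meets the orbit of $\partial_z$ through $(\rho,\theta_0,0)$, $\rho>0$, at heights $c\,(\theta+v(s,\theta))$ with $\theta\in\theta_0+\pi\Z$. By the above bound, these heights are pairwise distinct.

The part $|x|\le\delta$ of the $j$th neck is embedded. Indeed, it is obtained from a piece of the catenoid $C_j$ by a displacement that is $O^*(c\,\delta^{7/4})=o(\varepsilon_j)$ in the $C^2$-norm of the cylinder. On this part,
\begin{equation*}
\Big|\frac zc-\theta_j-\frac\pi2\Big|\le E_j\,(\ell_j+\log\delta)+o(1)=\frac{3\pi}8+o(1).
\end{equation*}
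Therefore, it does not meet the other sheets of the multigraph over the disk $|x|\le\delta$ of the $j$th column, since these have $\theta\le\theta_j-\pi+\delta$ or $\theta\ge\theta_j+2\pi-\delta$. It does not meet its image under $\iota$, which lies on the opposite side of $Z$. Finally, the parts $|x|\le\delta$ of necks with different indices lie at different heights, because $\theta_{j+1}-\theta_j\ge3>\frac{3\pi}4$. Thus, $\Sigma$ is properly embedded, and in particular orientable.

As an abstract surface, $\Sigma$ is obtained from the open disk $\Pi$ by removing $4g$ disks and joining the resulting boundary circles in pairs with $2g$ annuli. Hence, it is connected, has one end, and has genus $2g$.
\end{proof}

\begin{rem}
The proof also describes the handles as $c\to0$. The $2g$ necks have waist radius $(1+o(1))\,\pi c/(2|\log c|)$. Their distances to the axis are $(1+o(1))\,e^{t_j}/\sqrt{2|\log c|}$, and the configurations $(w_1,\dots,w_g)$ subconverge to a balanced staircase.
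\end{rem}

\appendix
\section{Fixed points with parameters}\label{app}
In the proof of Proposition~\ref{prop:allbutone}, we solved a fixed point equation and a finite-dimensional equation simultaneously. This is justified by the following standard consequence of Leray-Schauder degree theory.

\begin{propA}
Let $\cK$ be a nonempty compact convex subset of a Banach space $E$, and let $U\subset\R^n$ be open and bounded. Let $\mathcal T\colon\cK\times\overline U\to\cK$, $\Phi\colon\cK\times\overline U\to\R^n$ and $\Phi_0\colon\overline U\to\R^n$ be continuous maps, such that $|\Phi(u,p)-\Phi_0(p)|<|\Phi_0(p)|$ on $\cK\times\partial U$ and $\deg(\Phi_0,U,0)\ne0$. Then, there exists $(u,p)\in\cK\times U$ with $\mathcal T(u,p)=u$ and $\Phi(u,p)=0$.
\end{propA}

\begin{proof}
By Dugundji's extension theorem, there is a continuous retraction $P\colon E\to\cK$. Let $B\subset E$ be an open ball centered at the origin that contains $\cK$. For $t\in[0,1]$, the maps
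\begin{equation*}
(u,p)\longmapsto\big(u-t\,\mathcal T(Pu,p),\ (1-t)\,\Phi_0(p)+t\,\Phi(Pu,p)\big)
\end{equation*}
form a homotopy of compact perturbations of the identity, with no zeros on the boundary of $B\times U$. At $t=0$, the degree is $\deg(\Phi_0,U,0)\ne0$. Hence, there is a zero $(u,p)$ at $t=1$. Since $u=\mathcal T(Pu,p)$ belongs to $\cK$, we have $Pu=u$, and the conclusion follows.
\end{proof}

\end{document}
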